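# The Boone–Higman conjecture for monoids, inverse monoids and restriction monoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated semigroup has decidable word problem if and only if it embeds in a finitely presented congruence-free monoid. This settles the Boone–Higman conjecture for semigroups. We prove the same theorem within the varieties of inverse monoids and of restriction monoids.

## 1. Introduction

A semigroup is *congruence-free* if its only congruences are equality and the universal relation. This is the analogue of simplicity for groups. The Boone–Higman conjecture for semigroups asks whether every finitely generated semigroup with decidable word problem embeds in a finitely presented congruence-free semigroup; see [Ma, ACMU].

### Previous results

- Murskiĭ [Mu] and Belyaev [Be] proved Higman's embedding theorem for semigroups and inverse semigroups, respectively. Byleen [By] embedded every countable semigroup in a 2-generated congruence-free semigroup. Each of these results gives only one of the two required properties.
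- Maltcev [Ma] proved the conjecture for finite semigroups.
- Al-Kharousi, Cain, Maltcev and Umar [ACMU] constructed finitely presented congruence-free monoids containing $\langle a,b\mid a^nb=0\rangle$. Even the case of $\langle a,b\mid a^2b^2=0\rangle$ was posed as an open problem (Problem 1.2 of the arXiv version).
- The original conjecture for groups [BH] was recently proved in [O]. That statement covers submonoids of groups with decidable word problem, all of which are cancellative. We do not use it.

### The result

A *restriction monoid* is a one-object restriction category [CL]. That is, it is a monoid with an operation $x\mapsto x^+$ satisfying
$$x^+x=x,\qquad x^+y^+=y^+x^+,\qquad (x^+y)^+=x^+y^+,\qquad xy^+=(xy)^+x.$$
The basic example is the monoid of partial maps of a set, where $x^+$ is the identity on the domain of $x$. Write Mon, Inv and Res for the varieties of monoids, inverse monoids and restriction monoids.

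**Theorem A.** *Let $\mathcal V$ be Mon, Inv or Res, and let $M\in\mathcal V$ be finitely generated. Then $M$ has decidable word problem if and only if it embeds in a finitely presented $H\in\mathcal V$ whose underlying monoid is congruence-free.*

Generation, presentations and embeddings are taken in $\mathcal V$. Adjoining an identity gives the corresponding statements for semigroups and inverse semigroups. In particular, $\langle a,b\mid a^2b^2=0\rangle$ has such an embedding. The construction applies to every countable computable $M$, whether or not it is finitely generated.

### Method

Lanfranchi and Lemay [LL] make domains of definition into objects, so that a partial map becomes a total map out of its domain. In Section 3, we give an algorithm for adjoining free variables, whose gluing step in Inv and Res can be described as a pullback in their local category. This yields a computable extension $K$ of $M$ with strong separation properties.

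The basic domains of $H$ are cylinders, obtained by prescribing the tops of three stacks. Restriction to a cylinder is an endomorphism of a subalgebra $D$ of $H$. Finitely many relations therefore propagate to all cylinders, where they run a machine that computes the operations of $K$.

The difficulty is that unfinished computations are also elements of $H$, and they must not create congruences. We add an interrupt letter that gives any finitely many unfinished computations arbitrary, independent values in $K$ on a smaller cylinder.

Several ingredients are classical. The stacks are polycyclic monoids [NP], and Turing machines were encoded in higher-dimensional Thompson groups in [BB]. The folding in Lemma 1 adapts [JMMS]. Machines that halt from every configuration go back to [D, S]. We prove everything we need about these.

## 2. Conventions and reduction

Maps act on the right. In a restriction monoid, the elements $e=e^+$ are called *projections* and form a semilattice. We have $(xy)^+=(xy^+)^+\le x^+$. An inverse monoid is a restriction monoid with $x^+=xx^{-1}$.

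Fix $\mathcal V$. An *algebra* will mean a member of $\mathcal V$ with a distinguished zero, where in Res we require $0^+=0$. Homomorphisms preserve $0$. An algebra is *computable* if it has an effective enumeration with decidable equality and computable operations.

**Theorem B.** *Every computable algebra with $0\ne1$ embeds in a finitely presented algebra $H$ with the following property.*

**(S)** *For all distinct $x,x'\in H$ there are $a,b\in H$ with $\{axb,\,ax'b\}=\{0,1\}$.*

*Proof of Theorem A from Theorem B.* If $M$ has decidable word problem, adjoin a zero and apply Theorem B. By (S), a monoid congruence other than equality identifies $0$ with $1$, so it is universal.

To present $H$ finitely in $\mathcal V$, add a generator $0$ and the relations $0s=s0=0$ for all generators $s$, including $0$. In Res also add $0^+=0$. These relations make $0$ a zero. In Inv this follows by taking inverses. In Res it follows by induction on terms, since $0t=0$ implies $t^+0=0t^+=(0t)^+0=0$.

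The converse is Kuznetsov's argument [K]. Equality in a finitely presented $H$ is recursively enumerable. If $H$ is nontrivial and congruence-free, then $x\ne x'$ exactly when adding the relation $x=x'$ makes every generator equal to $1$. So inequality is recursively enumerable too. ∎

The rest of the paper proves Theorem B.

## 3. A computable extension

An *action* of an algebra $K$ on a set is a homomorphism to the algebra of partial maps of that set (partial injections, in Inv). A *$K$-map* between two such sets is a total function $h$ with $h(p\cdot k)=h(p)\cdot k$ whenever $p\cdot k$ is defined.

Let $\mathcal V$ be Inv or Res. The *local category* of $K$ [LL] has the projections as objects. Its morphisms $e\to f$ are the elements $k$ with $k^+=e$ and $kf=k$. For a projection $e\neq0$, let
$$\Omega_e=\operatorname{Hom}(e,1)=\{\omega\in K:\omega^+=e\}.$$
Put $\omega\cdot k=\omega k$ if $(\omega k)^+=e$, and leave it undefined otherwise. The identities above show that this is an action. We call $e$ the *root* of $\Omega_e$. We need three facts.

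**Representability.** The $K$-maps $\Omega_e\to X$ correspond to the points $p\in X$ for which $p\cdot e$ is defined. The map belonging to $p$ is $\omega\mapsto p\cdot\omega$.

**Gluing.** Let $\omega\in\Omega_e$, let $f\ne0$ be a projection, and put $d=(\omega f)^+$. This is the pullback of the inclusion $f\to1$ along $\omega$ in the local category. Consider pairs of $K$-maps $h:\Omega_e\to X$ and $h':\Omega_f\to X$ with $h(\omega)=h'(f)$. By representability, they correspond to the points $p$ for which $p\cdot d$ is defined. If $d=0$, there are none. Otherwise they correspond to $K$-maps $\Omega_d\to X$, by composition with
$$\Omega_e\to\Omega_d,\quad \omega'\mapsto d\omega',\qquad\qquad \Omega_f\to\Omega_d,\quad \omega'\mapsto d\omega\omega'.$$
The first map preserves the root. If $\omega=e$, so does the second.

**Change of root.** In Inv, any $\omega\in\Omega_e$ can be made the root, using the isomorphism $\Omega_e\to\Omega_{\omega^{-1}\omega}$ given by $\omega'\mapsto\omega^{-1}\omega'$.

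In all three varieties, $K$ acts faithfully on $\Omega(K)=K\setminus\{0\}$. In Mon, use right multiplication, undefined when the product is zero. In Inv and Res, use $\Omega(K)=\bigsqcup_e\Omega_e$. Here nonzero elements $k,k'$ with the same action satisfy $k^+k'=k$ and $k'^+k=k'$, so they are equal.

Write $K[Y]$ for the algebra obtained by freely adjoining a set $Y$ of variables. It contains $K$ as a retract.

**Lemma 1.** *If $K$ is computable with $0\neq1$, then $K[y_1,y_2,\dots]$ is computable, uniformly in $K$.*

*Proof.* Put $Y=\{y_1,y_2,\dots\}$. In Mon, each nonzero element has a unique form $k_0y_{i_1}k_1\cdots y_{i_m}k_m$ with all $k_j\neq0$. This proves that case.

Now take Inv or Res. A *diagram* is a finite tree with the following data.

- Each vertex carries its own copy of some $\Omega_e$, called a *lobe*.
- Each edge is a triple $(p,y,p')$, where $y\in Y$ and $p,p'$ are points in the lobes at its two ends.
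- Two points $s,t$ of the lobes are marked.

In Res we also require that $s$ is a root, that every edge is directed away from the lobe of $s$, and that every edge ends at a root.

A *realization* in a $K[Y]$-set $X$ is a $K$-map $h$ from the union of the lobes to $X$ such that $h(p)\cdot y=h(p')$ for every edge. The diagram *represents* a term $g$ if, in every $X$, the graph of $g$ is the set of pairs $(h(s),h(t))$ given by realizations.

By induction on a term $g$, we either construct a diagram representing it or find that $g=0$.

- A term with a zero subterm is zero.
- For a nonzero $k\in K$, use the lobe $\Omega_{k^+}$, with $s=k^+$ and $t=k$.
- For $y\in Y$, use two copies of $\Omega_1$, with roots $s,t$ and the edge $(s,y,t)$.
- For $g^+$, replace $t$ by $s$. For $g^{-1}$, interchange $s$ and $t$.
- For $gg'$, glue the point $t$ of the first diagram to the point $s$ of the second, changing root first in Inv. Keep the other two marks. If $d=0$, the product acts as the empty map on every $X$, so it is zero.

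Next we fold the diagram. Suppose it has distinct edges $(p,y,p')$ and $(p,y,p'')$. Every realization identifies $p'$ with $p''$, and these points lie in different lobes because the diagram is a tree. Glue them and identify the two edges. In Res both points are roots, so the extra requirements are preserved. In Inv, also fold pairs $(p',y,p)$ and $(p'',y,p)$.

Each fold either shows that $g=0$ or gives a diagram for $g$ with fewer lobes. When no fold remains, the edges make the union $X_g$ of the lobes into a $K[Y]$-set with a computable action. The identity is a realization, so $s\cdot g=t$ in $X_g$. In particular $g\ne0$.

Every realization is a $K[Y]$-map out of $X_g$, by induction on terms. Hence, if $s\cdot g'=t$ in $X_g$, then $g'$ extends $g$ in every action. Since $K[Y]$ has a faithful action, two nonzero terms $g,g'$ are equal exactly when this test and the symmetric test in $X_{g'}$ both succeed. All the steps are effective. ∎

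**Lemma 2.** *Every computable algebra $K$ with $0\ne1$ embeds, uniformly and effectively, in a computable algebra $K^\sharp$ with this property: for distinct $k,k'\in K$ there are $a,b\in K^\sharp$ with $\{akb,ak'b\}=\{0,1\}$.*

*Proof.* Put $\Omega=\Omega(K)$. In Inv, let $L=K$. In Mon and Res, let $L=K[b_\omega:\omega\in\Omega]$. Let $X$ consist of the sequences $\omega_1\cdots\omega_nz$ with $n\ge0$, $\omega_i\in\Omega$ and $z\in\Omega(L)$.

Let $K$ act on the first entry of a sequence. For $v\in\Omega^*$, let $a_v$ prepend $v$. When $n\ge1$, let $b_\omega$ delete the first entry if it equals $\omega$, and be undefined otherwise. When $n=0$, let $b_\omega$ be undefined in Inv and act through $L$ in the other two cases. Let $K^\sharp$ be the algebra generated by these maps. Then
$$a_\omega k=\begin{cases}a_{\omega\cdot k}&\text{if }\omega\cdot k\text{ is defined},\\0&\text{otherwise},\end{cases}\qquad
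a_\omega b_{\omega'}=\begin{cases}1&\text{if }\omega=\omega',\\0&\text{otherwise}.\end{cases}\tag{1}$$
Since $K$ acts faithfully on $\Omega$, this gives the required separation.

In Inv, we have $b_\omega=a_\omega^{-1}$. The identities (1) and their inverses effectively reduce each element to $0$ or to $a_u^{-1}ka_v$ with $k\ne0$. The triple $(u,k,v)$ is determined by the action on the shortest sequences in the domain.

In Mon and Res, $L$ acts on $X$. For a term $g$ of $L$, the product $a_vg$ effectively reduces to the form $g'a_{v'}$ with $g'\in L$. This follows by induction on $g$, using (1) and, in Res, the identities
$$a_vg^+=(a_vg)^+a_v,\qquad (g'a_{v'})^+=g'^+.$$
So each element of $K^\sharp$ reduces to $0$ or to $ga_v$ with $0\ne g\in L$. The pair $(g,v)$ is determined by the action on the sequences with $n=0$. Equality is therefore decidable by Lemma 1. ∎

**Proposition 3.** *Every computable algebra $K_0$ with $0\neq1$ embeds in an infinite computable algebra $K$ such that:*

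1. *$K$ satisfies* (S);
2. *for every finite $Y$, any two distinct elements of $K[Y]$ have distinct images under some homomorphism $K[Y]\to K$ fixing $K$.*

*Proof.* Put $K_{n+1}=(K_n[y_1,y_2,\dots])^\sharp$, with new variables at each stage, and let $K=\bigcup_n K_n$. By uniformity, $K$ is computable. Lemma 2 gives (1).

Two distinct elements of $K[Y]$ come from distinct elements of some $K_n[Y]$. Sending $Y$ to distinct new variables embeds $K_n[Y]$ in $K_{n+1}$. This gives (2). ∎

Fix this $K$. Enumerate it computably and without repetition as $k_0=1,\ k_1=0,\ k_2,\dots$.

## 4. Names and a machine

Let $B=\{\alpha,\beta,\sigma\}$ and $A=B\cup\{\tau\}$. The letter $\tau$ will be the interrupt. Write $\varepsilon$ for the empty word and $u^R$ for the reverse of $u$. Define an injective morphism $E:A^*\to\{\alpha,\beta\}^*$ by
$$E(\tau)=\alpha\alpha,\quad E(\sigma)=\beta\beta,\quad E(\alpha)=\alpha\beta,\quad E(\beta)=\beta\alpha.$$
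Its image consists of all words of even length.

A *pattern* is a word over $A\cup\{\xi,\zeta\}$ containing at least one of the new symbols $\xi,\zeta$. For a pattern $\pi$, define $\pi[n]\in A^*$ by substituting
$$\xi_n=\tau\sigma^n\tau,\qquad \zeta_n=E(\xi_n)=\alpha\alpha\,\beta^{2n}\alpha\alpha$$
for $\xi$ and $\zeta$. If $n>|\pi|$, the maximal runs of $\sigma$ or of $\beta$ of length at least $n$ in $\pi[n]$ are exactly the centres of the substituted blocks. So distinct patterns of length less than $n$ give distinct words.

**Lemma 4.** *There is a computable map $F:A^*\to K$ such that:*

1. *$F(\sigma^m)=k_m$ for all $m\ge0$;*
2. *for any distinct patterns $\pi_1,\dots,\pi_l$ and any $x_1,\dots,x_l\in K$, there are infinitely many $n$ with $F(\pi_i[n])=x_i$ for all $i$.*

*Proof.* Define $F$ on powers of $\sigma$ by (1). List all the requirements in (2), each infinitely often. At stage $s$, take the $s$-th requirement. Choose $n$ larger than the lengths of its patterns and of all words treated at earlier stages. The words $\pi_i[n]$ are distinct, are longer than $n$, and are not powers of $\sigma$. So we may put $F(\pi_i[n])=x_i$. Then give the value $1$ to all words of length at most $s$ that still have no value. ∎

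Call $w$ a *name* of $F(w)$. Every element of $K$ has infinitely many names. Define three binary operations:
$$o_1(x,y)=o_2(x,y)=xy,\qquad o_3(x,y)=\begin{cases}xy&\text{in Mon},\\x^{-1}y&\text{in Inv},\\x^+y&\text{in Res}.\end{cases}$$
Define a total computable function $G:B^*\to\{1,2,3\}\times B^*\times\mathbb N$ as follows.

- $G(\sigma E(w))=(1,\sigma^m,0)$, where $F(w)=k_m$.
- For $j=2,3$, put $G(\sigma^jE(w))=(j,\sigma^m,m')$, where $o_j(k_m,k_{m'})=F(w)$. Make the choices so that, for each $j$, every pair $(m,m')$ occurs for some $w$.
- $G(z)=(1,z,0)$ for all other $z$.

To make the choices in the second clause, list all pairs $(m,m')$. If $w$ is the $i$-th name of $F(w)$ in shortlex order, use the $i$-th pair whenever it satisfies the equation. Otherwise use $(0,m')$ with $k_{m'}=F(w)$.

A *two-stack machine* has finitely many states. Its configurations are triples $(q;u,v)$ with $u,v\in B^*$, where the top of each stack is on the left. Each non-halting state, or *working state*, reads one fixed stack. It removes the top letter or finds that stack empty. According to the outcome, it then pushes fixed words on the two stacks and enters a specified state.

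**Lemma 5.** *There is a two-stack machine with halting states $h_1,h_2,h_3$ and a working state $r$ such that:*

1. *$r$ reads stack 1, and on finding a letter it moves that letter to stack 2 and stays in state $r$;*
2. *if $G(z)=(j,u,m)$, the run from $(r;z^R,\varepsilon)$ ends at $(h_j;u^R,\sigma^m)$;*
3. *the machine halts from every configuration.*

*Proof.* Regard $u^Rv$ as the tape. A *sweep* first moves stack 1 onto stack 2. It then passes stack 2 through a finite-state transducer onto stack 1, and may append a final word. Finite information can be kept between sweeps. A sweep terminates from any of its intermediate configurations.

Take a Turing machine $T$ with a one-way infinite tape which, on input $z$ with $G(z)=(j,u,m)$, halts in its $j$-th final state with output $u\alpha\sigma^m$. Code tape cells by blocks of a fixed length over $B$. Each cell has an input track, a work track for $T$, and a clock bit. Invalid or incomplete blocks are read as blank cells. Use the following program.

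0. Encode the given word on the input track. Let $r$ be the state that begins this sweep.
1. Let $z$ be the longest blank-free prefix of the input track. Append a blank cell, write the initial configuration of $T$ on $z$ on the work track, and clear all clock bits.
2. If all clock bits are set, go to step 1. Otherwise set one more bit and simulate one step of $T$ by a local rule, without adding cells. A head that leaves the tape is lost. If a final state of $T$ appears, remember its index $j$ and go to step 3. Otherwise repeat step 2.
3. Decode the work track. Move the initial run of $\sigma$'s on stack 1 to stack 2, delete the next letter of stack 1 if there is one, and enter $h_j$.

Each execution of steps 0–2 takes a bounded number of sweeps, and step 3 always terminates. The clock prevents step 2 from repeating forever. So, from any configuration, the machine halts or reaches the start of step 1. From then on $z$ is fixed, and $T$ is simulated on $z$ with increasing time and space bounds until it halts. This proves (2) and (3). ∎

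Let $Q$ consist of the states of this machine and two new states: $\ell$, which looks up a name, and $\kappa$, which applies the code $E$. The new states do not count as working states. To the working states $q$ assign distinct nonempty powers $\mu_q$ of $\sigma$.

## 5. The presentation

We use three stacks, whose alphabets are regarded as disjoint.

| Stack | Data letters | Stop letters | Blanks |
|---|---|---|---|
| 1 and 2 | $A$ | $\bot$ | two new letters |
| 3 | $c',c''$ for $c\in A$ | $Q$ | two new letters |

The letters $c'$ and $c''$ are instructions to push $c$ on stack 1 and stack 2, respectively. Let $N$ be the monoid of triples of words over these alphabets. Identify a word on one stack with the triple whose other entries are empty.

The algebra $H$ has a generator $\lambda$ and, for each letter $c$ of each stack, generators $p_c$ (push) and $p_c^*$ (pop). The stack relations are as follows.

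**(P)** For letters $c,d$ of the same stack, $p_cp_d^*$ is $1$ if $c=d$ and $0$ otherwise. Pushes and pops of one stack commute with those of the other stacks. In Res, also $p_c^+=1$ and $(p_c^*)^+=p_c^*p_c$.

In Inv, these relations imply $p_c^*=p_c^{-1}$. Extend the notation to $N$ by $p_{\mathbf{uv}}=p_{\mathbf v}p_{\mathbf u}$ and $p^*_{\mathbf{uv}}=p^*_{\mathbf u}p^*_{\mathbf v}$. For $g\in H$, $\mathbf u\in N$ and $q\in Q$, put
$$e_{\mathbf u}=p_{\mathbf u}^*p_{\mathbf u},\qquad g|_{\mathbf u}=p_{\mathbf u}\,g\,p_{\mathbf u}^*,\qquad q(u,v)=\lambda|_{(u,v,q)}.$$
We call $g|_{\mathbf u}$ the *restriction* of $g$ by $\mathbf u$. Note that $(g|_{\mathbf u})|_{\mathbf v}=g|_{\mathbf{uv}}$.

The relations for $\lambda$ are:

- **(L1)** $\lambda e_c=e_c\lambda$ for every letter $c$.
- **(L2)** For each stop letter $c$, the element $\lambda|_c$ commutes with the pushes and pops of the stack of $c$.
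- **(L3)** $\lambda|_c=\lambda$ for every blank $c$.
- **(L4)** $\lambda|_{(\varepsilon,\varepsilon,c')}=\lambda|_{(c,\varepsilon,\varepsilon)}$ and $\lambda|_{(\varepsilon,\varepsilon,c'')}=\lambda|_{(\varepsilon,c,\varepsilon)}$ for $c\in A$.

The machine relations are:

- **(M1)** $\ell(c,\varepsilon)=\ell(\varepsilon,c)$ for $c\in A$.
- **(M2)** $\kappa(\varepsilon,c)=\kappa(E(c)^R,\varepsilon)$ for $c\in A$, and $\kappa(\varepsilon,\bot)=r(\varepsilon,\bot)$.
- **(M3)** There is one relation for each machine rule. Suppose the rule reads stack 1 in state $q$, pushes $u,v$ and enters $\tilde q$. The relation is $q(c,\varepsilon)=\tilde q(u,v)$ if the rule reads $c\in B$, and $q(\bot,\varepsilon)=\tilde q(u\bot,v)$ if it finds the stack empty. Rules reading stack 2 are treated symmetrically.
- **(M4)** For each working state $q$: if $q$ reads stack 1, then $q(\tau,\varepsilon)=\ell(\varepsilon,\mu_q\tau)$; if $q$ reads stack 2, then $q(\varepsilon,\tau)=\ell(\varepsilon,\tau\mu_q)$.
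- **(M5)** $h_j(\varepsilon,\varepsilon)=o_j\big(\ell(\varepsilon,\bot),\ell(\bot,\varepsilon)\big)$ for $j=1,2,3$.
- **(M6)** $\ell(\bot,\varepsilon)=\kappa(\sigma^j\bot,\varepsilon)$ for $j=1,2,3$.
- **(M7)** $\ell(\bot,\bot)=1$ and $\ell(\bot,\sigma\bot)=0$.

This presentation is finite. Let $D$ be the subalgebra generated by all $\lambda|_{\mathbf u}$ with $\mathbf u\in N$.

**Lemma 6.**

1. *$\lambda|_{\mathbf u}$ is unchanged if we delete a blank from $\mathbf u$, or delete everything after a stop letter on one stack.*
2. *$\lambda$ commutes with every $e_{\mathbf u}$.*
3. *Every restriction is an endomorphism of $D$, and restriction by a blank is the identity on $D$.*
4. *Every element of $H$ has the form $p_{\mathbf u}^*\,g\,p_{\mathbf v}$ with $g\in D$.*

*Proof.* Fix a stack $i$. If $c$ is a data letter or a blank of that stack, then (L3) and (L4) give
$$\lambda|_c=\lambda|_{\mathbf t}\quad\text{for some }\mathbf t\in N\text{ whose }i\text{-th entry is empty}.\tag{2}$$

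(1) Let $z$ be a word on stack $i$ without stop letters. Restrictions on different stacks commute. So induction using (2) gives a triple $\mathbf t$, with empty $i$-th entry, such that
$$\lambda|_{zz'}=(\lambda|_{z'})|_{\mathbf t}$$
for every word $z'$ on stack $i$. It therefore suffices to treat a blank or stop letter at the beginning of the word, where (L3) or (L2) applies. Then restrict on the other two stacks.

(2) It suffices to treat a word on one stack. We use induction on its length. By (L1),
$$p_c\lambda=\lambda|_c\,p_c,\qquad \lambda p_c^*=p_c^*\,\lambda|_c.$$
Since $e_{cz}=p_c^*e_zp_c$, it is enough that $\lambda|_c$ commutes with $e_z$. For a stop letter this follows from (L2). For any other letter, equation (2) writes $\lambda|_c$ as a product of $\lambda$ with pushes and pops of other stacks. All of these commute with $e_z$, by induction and (P).

(3) First consider Res. For a projection $f$,
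$$p_c^*fp_c=(p_c^*f)^+p_c^*p_c=(p_c^*f)^+.$$
Induction gives
$$(p_{\mathbf u}^*f)^+=p_{\mathbf u}^*fp_{\mathbf u}.\tag{3}$$
In particular, $e_{\mathbf u}$ is a projection.

It follows that, in each variety, the elements commuting with every $e_{\mathbf u}$ form a subalgebra $\Delta$. For $g\in\Delta$ we have
$$p_{\mathbf u}g=g|_{\mathbf u}\,p_{\mathbf u},\qquad g\,p_{\mathbf u}^*=p_{\mathbf u}^*\,g|_{\mathbf u}.\tag{4}$$
These equations and $e_{\mathbf v}=p_{\mathbf u}e_{\mathbf{uv}}p_{\mathbf u}^*$ show that $g|_{\mathbf u}\in\Delta$. They also show that restriction is multiplicative on $\Delta$. It clearly preserves $0$, $1$ and inverses. In Res,
$$(g^+)|_{\mathbf u}=(p_{\mathbf u}g)^+p_{\mathbf u}p_{\mathbf u}^*=(g|_{\mathbf u}\,p_{\mathbf u})^+=(g|_{\mathbf u})^+.$$
So restriction is an endomorphism of $\Delta$. By part (2), $D\subseteq\Delta$. Restriction maps generators of $D$ to generators, and restriction by a blank fixes them by part (1).

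(4) Elements of this form include $0$, $1$ and the generators. By (P), a product $p_{\mathbf v}p_{\mathbf u}^*$ is either $0$ or of the form $p_{\mathbf a}^*p_{\mathbf b}$. Equation (4) then gives closure under multiplication. Closure under inverses is clear. In Res, equation (3) gives $(p_{\mathbf u}^*gp_{\mathbf v})^+=p_{\mathbf u}^*g^+p_{\mathbf u}$. ∎

By part (3), each machine relation remains true when a word $u$ is appended to every first argument and a word $v$ to every second argument. We use this, and part (1), without further comment.

## 6. The embedding

For $w\in A^*$, put $[w]=\ell(\bot,w\bot)$. This element is fixed by every restriction, since all three of its words end in stop letters.

**Proposition 7.** *The map $\iota(k_m)=[\sigma^m]$ is an embedding $K\to D$, and $[w]=\iota(F(w))$ for all $w\in A^*$.*

*Proof.* Suppose $G(z)=(j,u,m)$. Lemma 5 and the relations (M3), (M5) and (M1) give
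$$r(z^R\bot,\bot)=h_j(u^R\bot,\sigma^m\bot)=o_j([u],[\sigma^m]).\tag{5}$$
By (M6) and (M2), for $j=1,2,3$,
$$[w]=\kappa(\sigma^j\bot,w\bot)=r\big((\sigma^jE(w))^R\bot,\bot\big).\tag{6}$$
Relation (M7) says that $\iota$ preserves $1$ and $0$. Taking $j=1$ in (5) and (6) gives $[w]=\iota(F(w))$. Taking $j=2,3$ then gives
$$\iota(o_j(k,k'))=o_j(\iota(k),\iota(k'))$$
for all $k,k'\in K$, because every pair occurs in the definition of $G$. Hence $\iota$ is a homomorphism.

For injectivity we construct an action of $H$. First define a value $V(q;u,v)\in K$ for all $q\in Q$ and $u,v\in A^*$. Put
$$V(\ell;u,v)=F(u^Rv),\qquad V(h_j;u,v)=o_j(F(u^R),F(v)).$$
For any other state, rewrite the expression $q(u\bot,v\bot)$ by (M2)–(M4), read from left to right, until the state is $\ell$ or some $h_j$. Then take that value. Exactly one rule applies at each step. The process terminates because $\kappa$ consumes stack 2, and the machine then either meets $\tau$ or halts, by Lemma 5(3).

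Let $\mathcal X$ be the set of triples of infinite words over the stack alphabets in which each word has infinitely many stop letters. Given $\mathbf x\in\mathcal X$, delete its blanks and cut each word after its first stop letter. Carry out the push instructions on stack 3 from left to right. This leaves a triple $(u\bot,v\bot,q)$. Put $\varphi(\mathbf x)=V(q;u,v)$.

On $\mathcal X\times\Omega(K)$, let $p_c$ prepend $c$ to its stack, let $p_c^*$ be the inverse partial map, and put
$$(\mathbf x,\omega)\cdot\lambda=(\mathbf x,\ \omega\cdot\varphi(\mathbf x)).$$
Then $\lambda|_{\mathbf u}$ acts on the fibre over $\mathbf x$ by $\varphi(\mathbf{ux})$. The algebra operations on such maps are computed fibre by fibre.

Relations (P), (L1)–(L4) and (M1)–(M5) now hold by construction. Relation (M7) holds because $F(\varepsilon)=1$ and $F(\sigma)=0$. For (M6), write $G(\sigma^jE(w))=(j,\sigma^m,m')$. Then
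$$V(\kappa;\sigma^j,w)=o_j(k_m,k_{m'})=F(w)=V(\ell;\varepsilon,w).$$
So $H$ acts. The element $\iota(k)$ acts as $k$ on every fibre, and $K$ acts faithfully on $\Omega(K)$. Hence $\iota$ is injective. ∎

## 7. Separation

Call a word *open* if it lies in $A^*$ and *closed* if it lies in $A^*\bot$. In this section, the arguments $u,v$ are always open or closed words. The *waiting terms* are the following formal expressions:

- **(a)** $\ell(u,v)$, where $u\in\{\varepsilon,\bot\}$ and $u,v$ are not both closed;
- **(b)** $q(\varepsilon,v)$, where $q$ is a working state reading stack 1;
- **(c)** $q(u,\varepsilon)$, where $q$ is a working state reading stack 2;
- **(d)** $\kappa(u,\varepsilon)$, where $u$ is not of the form $(\sigma^jE(w))^R\bot$ with $j\in\{1,2,3\}$;
- **(e)** $\lambda|_{(u,v,\varepsilon)}$.

**Lemma 8.** *$D$ is generated by $\iota(K)$ and the waiting terms.*

*Proof.* Let $D'$ be the subalgebra they generate. By Lemma 6(1) and (L4), every generator of $D$ equals a term of type (e) or a term $q(u,v)$ with $q\in Q$. We treat the states in turn.

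By (M1), $\ell(u,v)$ equals a term of type (a) or some $[w]$. So it lies in $D'$. By (M5), every $h_j(u,v)$ lies in $D'$ too.

For a working state $q$, apply (M3) for as long as possible. These steps follow the machine's run on the longest prefixes of $u$ and $v$ that lie in $B^*$. So they stop, by Lemma 5(3). There are three ways to stop.

- The state is some $h_j$, a case already treated.
- The next letter read is $\tau$. Then (M4) gives a term with state $\ell$.
- The word to be read is the empty open word. Then the term has type (b) or (c).

Finally, apply (M2) to $\kappa(u,v)$. If $v$ is closed, we reach the working state $r$. Otherwise we reach some $\kappa(\tilde u,\varepsilon)$. This has type (d) unless $\tilde u=(\sigma^jE(w))^R\bot$ with $j\in\{1,2,3\}$. In that case it equals $\ell(\bot,w)$, by (M2) and (M6). ∎

The next lemma is the purpose of the interrupt.

**Lemma 9.** *Given distinct waiting terms $t_1,\dots,t_l$ and any $x_1,\dots,x_l\in K$, there is $\mathbf w\in N$ with $t_i|_{\mathbf w}=\iota(x_i)$ for all $i$.*

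*Proof.* Let $z_n$ be the instruction word that prepends $\zeta_n\alpha$ to stack 2. Put
$$\mathbf w_n=(\tau\xi_n\bot,\ \tau\xi_n\bot,\ z_n\ell).$$
We shall attach to each waiting term $t$ a pattern $\pi_t$ such that
$$t|_{\mathbf w_n}=\big[\,\pi_t[n]\,\big]\quad\text{for all }n,\tag{7}$$
and show that distinct terms have distinct patterns. Lemma 4 and Proposition 7 then finish the proof.

For $u,v\in A^*$, define
$$\mathrm L(u)=\xi\tau u^R,\qquad \mathrm L(u\bot)=u^R,\qquad \mathrm R(v)=v\tau\xi,\qquad \mathrm R(v\bot)=v.$$
Since $\xi_n$ is a palindrome, these describe the two halves of the tape after restriction by $\mathbf w_n$. Both maps are injective.

For a word $P$ over $A\cup\{\xi\}$, obtain $P^\diamond$ by inserting $\mu_r$ immediately before its last $\tau$. If it has no $\tau$, put $P^\diamond=P$. The map $P\mapsto P^\diamond$ is injective. The patterns are as follows.

| Type | $t$ | $\pi_t$ |
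|---|---|---|
| (a) | $\ell(u,v)$ | $\mathrm L(u)\,\mathrm R(v)$ |
| (b) | $q(\varepsilon,v)$ | $\xi\,\mu_q\tau\,\mathrm R(v)$ |
| (c) | $q(u,\varepsilon)$ | $\mathrm L(u)\,\tau\mu_q\,\xi$ |
| (d) | $\kappa(u,\varepsilon)$ | $\mathrm L(u)^\diamond\,\alpha\alpha\,\zeta$ |
| (e) | $\lambda\vert_{(u,v,\varepsilon)}$ | $\mathrm L(u)\,\zeta\alpha\,\mathrm R(v)$ |

*Verification of (7).* Type (a) follows from (M1). Types (b) and (c) follow from (M4) and (M1). Type (e) follows from (L4) and (M1).

In type (d), relation (M2) encodes $\tau\xi_n$ as $\alpha\alpha\zeta_n$ and enters state $r$. This state moves left through letters of $B$. If $\mathrm L(u)$ contains $\tau$, it reaches the last such letter, and (M4) inserts $\mu_r$ before it. This gives (7).

Otherwise $u=u_0\bot$ with $u_0\in B^*$, and the term equals $r(z^R\bot,\bot)$, where $z=u_0^R\alpha\alpha\zeta_n$. The suffix $\alpha\alpha\zeta_n$ has even length and contains no $\sigma$. So if $z$ had the form $\sigma^jE(w)$ with $j\in\{1,2,3\}$, then $u_0^R$ would too. The definition of type (d) excludes this. Hence $G(z)=(1,z,0)$, and equation (5) gives the value $[z]$, as required.

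*Distinctness.* Patterns of type (d) contain $\zeta$ only as their last symbol. Those of type (e) contain it exactly once, and not as their last symbol. The other types do not contain it. Within types (d) and (e), the term is recovered from the injectivity of $\mathrm L$, $\mathrm R$ and $\diamond$.

Among types (a)–(c), a pattern begins with $\xi\sigma$ exactly in type (b), and ends with $\sigma\xi$ exactly in type (c). In those cases, the run of $\sigma$'s between that $\xi$ and the nearest $\tau$ is $\mu_q$, which determines $q$. The rest of the pattern determines the remaining argument. In type (a), the pattern begins with $\xi$ exactly when $u=\varepsilon$. This determines $u$, and then $v$. ∎

**Lemma 10.** *If $g,g'\in D$ are distinct, then $g|_{\mathbf w}$ and $g'|_{\mathbf w}$ are distinct elements of $\iota(K)$ for some $\mathbf w\in N$.*

*Proof.* By Lemma 8, there is a finite set $Y$ of waiting terms such that $g,g'$ are the images of elements $\tilde g,\tilde g'$ under the natural homomorphism $K[Y]\to D$. Necessarily $\tilde g\ne\tilde g'$.

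By Proposition 3(2), some homomorphism $\rho:K[Y]\to K$ fixing $K$ separates them. By Lemma 9, choose $\mathbf w$ with $t|_{\mathbf w}=\iota(\rho(t))$ for all $t\in Y$. Restriction by $\mathbf w$ is an endomorphism of $D$ fixing $\iota(K)$. Therefore
$$g|_{\mathbf w}=\iota(\rho(\tilde g))\ne\iota(\rho(\tilde g'))=g'|_{\mathbf w}.\qquad∎$$

*Proof of Theorem B.* The algebra $H$ is finitely presented, and it contains the given algebra by Propositions 3 and 7. It remains to prove (S). Let
$$x=p_{\mathbf u}^*\,g\,p_{\mathbf v},\qquad x'=p_{\mathbf u'}^*\,g'\,p_{\mathbf v'}$$
be distinct, with $g,g'\in D$. If one of them is zero, write it using the same two triples as the other. We first multiply $x$ and $x'$ by common left and right factors to obtain two distinct elements of $D$.

If $(\mathbf u,\mathbf v)=(\mathbf u',\mathbf v')$, multiply by $p_{\mathbf u}$ on the left and $p_{\mathbf v}^*$ on the right. This gives $g\ne g'$.

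Otherwise $g$ and $g'$ are both nonzero. Suppose $\mathbf u$ and $\mathbf u'$ differ on stack $i$. After interchanging $x$ and $x'$ if necessary, $u_i'$ is not a prefix of $u_i$. Since stack $i$ has two blanks, we can choose a blank $c$ such that neither of $u_ic$ and $u_i'$ is a prefix of the other. Then $p_{\mathbf uc}\,p_{\mathbf u'}^*=0$. By Lemma 6(3),
$$p_{\mathbf uc}\,x\,p_{\mathbf vc}^*=g|_c=g\ne0,\qquad p_{\mathbf uc}\,x'\,p_{\mathbf vc}^*=0.$$
If instead $\mathbf v$ and $\mathbf v'$ differ, the same argument applies with $c$ chosen so that $p_{\mathbf v'}\,p_{\mathbf vc}^*=0$.

Restriction is itself a two-sided multiplication. So Lemma 10 turns these two elements of $D$ into distinct elements of $\iota(K)$. Proposition 3(1) then turns them into $0$ and $1$, in some order. This proves (S), and with it Theorems B and A. ∎
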